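\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Res}{Res}
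\DeclareMathOperator{\area}{area}

\begin{document}

\title{Mating neutral quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For real $\theta$, put $f_\theta(z)=e^{2\pi\ii\theta}z+z^2$. We prove that $f_\theta$ and $f_\nu$ have a conformal mating, unique up to M\"obius conjugacy, whenever both Julia sets are locally connected and $\theta+\nu\notin\Z$. No arithmetic condition is imposed. This answers in full a question asked by Milnor in 2004.

The main new ingredient is a summability estimate for push-forwards of quadratic differentials. Combined with an a priori bound of Dudko and Luo, it transfers the dynamics near the Siegel disk of the polynomial quasiconformally to the candidate rational map. We also obtain the local connectivity of the Julia set of that map.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mating and definitions}

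Mating was introduced by Douady and Hubbard \cite{Dou83} as a way of building a rational map out of two polynomials. We begin with the version of the definition used here. Its variants are compared in \cite{PM12}.

Let $f_1,f_2$ be monic quadratic polynomials with connected and locally connected Julia sets $J(f_i)$, and let $K(f_i)$ be their filled Julia sets. The inverse B\"ottcher map $\Xi_i:\C\setminus\overline\D\to\C\setminus K(f_i)$ is tangent to the identity at infinity and satisfies $f_i(\Xi_i(w))=\Xi_i(w^2)$. It extends continuously to the unit circle, where it defines the \emph{Carath\'eodory loop}
\[
\eta_i:\T=\R/\Z\to J(f_i),\qquad \eta_i(t)=\Xi_i(e^{2\pi\ii t}).
\]
\emph{Ray equivalence} is the equivalence relation on $K(f_1)\sqcup K(f_2)$ generated by $\eta_1(t)\sim\eta_2(-t)$, $t\in\T$.

\begin{defi}[Conformal mating]
A quadratic rational map $F$ is a \emph{conformal mating} of $f_1$ and $f_2$ if there are continuous maps $\phi_i:K(f_i)\to\EC$, conformal in the interiors, such that
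\begin{itemize}
\item $\phi_i\circ f_i=F\circ\phi_i$ for $i=1,2$;
\item the images of $\phi_1$ and $\phi_2$ cover $\EC$; and
\item for $i,j\in\{1,2\}$, $\phi_i(z)=\phi_j(w)$ exactly when $z$ and $w$ are ray equivalent.
\end{itemize}
When such an $F$ exists, $f_1$ and $f_2$ are \emph{conformally mateable}.
\end{defi}

\subsection{History and results}

By the work of Rees, Shishikura and Tan \cite{Ree92,Shi00,Tan92}, two postcritically finite quadratic polynomials are conformally mateable unless they lie in conjugate limbs of the Mandelbrot set. Ha\"issinsky and Tan \cite{HT04} extended this to geometrically finite polynomials. These results rest on Thurston's theorem \cite{DH93}. Polynomials with a recurrent critical point in the Julia set have required other tools, such as puzzles and complex bounds \cite{YZ01,AY09,Yan15}.

Consider the neutral family
\[
f_\theta(z)=e^{2\pi\ii\theta}z+z^2,\qquad\theta\in\R.
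\]
The following question appears in \cite[p.\,61]{Mil04}.

\begin{ques}[Milnor]
Are $f_\theta$ and $f_\nu$ conformally mateable whenever both Julia sets are locally connected and $\theta+\nu\notin\Z$?
\end{ques}

The answer is known to be positive when
\begin{itemize}
\item $\theta$ and $\nu$ are of bounded type (Yampolsky and Zakeri \cite{YZ01});
\item $\theta$ and $\nu$ are rational (Ha\"issinsky and Tan \cite{HT04});
\item one is of bounded type and the other is rational (Fu and Yang \cite{FY23}).
\end{itemize}
As reported in \cite{FY23}, G.~Zhang announced a positive answer for typical pairs of irrational numbers in 2011. Bounded type Siegel polynomials have also been mated with postcritically finite ones \cite{FZ24}. For arbitrary rotation numbers, Dudko and Luo \cite{DL25} proved uniform bounds on the postcritical sets of quadratic rational maps with two neutral fixed points, building on \cite{DLy22,DLL25}.

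Our main result settles Milnor's question.

\begin{thmx}\label{thm:A}
Let $\theta,\nu\in\R$ with $\theta+\nu\notin\Z$. If $J(f_\theta)$ and $J(f_\nu)$ are locally connected, then $f_\theta$ and $f_\nu$ are conformally mateable. Up to M\"obius conjugacy, their only conformal mating is
\[
F_{\theta,\nu}(z)=\frac{e^{2\pi\ii\theta}z+z^2}{1+e^{2\pi\ii\nu}z},
\]
and the Julia set of this map is locally connected.
\end{thmx}

The set $J(f_\theta)$ is locally connected for rational $\theta$. By Petersen and Zakeri \cite{PZ04}, the same holds when the continued fraction coefficients of $\theta$ satisfy $\log a_n=O(\sqrt n)$, which is a condition of full measure. So, for each rational $\nu$, Theorem \ref{thm:A} extends the theorem of \cite{FY23} from a null set of $\theta$ to almost every $\theta$, and indeed to every irrational $\theta$ for which the mating is defined.

\subsection{Quasiconformal transfer and contraction}

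To prove that $F_{\theta,\nu}$ is a mating, one has to show that the iterated preimages of sets touching its Siegel disks shrink. For bounded type, this is derived from complex bounds for a Blaschke model in \cite{YZ01}, and from the contraction lemma of \cite{WYZZ} in \cite{FY23}. In our setting the rotation numbers carry no usable arithmetic information. Local connectivity gives the shrinking for the polynomials, with no rate, and the problem is to carry it over to the rational map. Our second result does this.

\begin{thmx}\label{thm:B}
Suppose that $f_\theta$ has a Siegel disk $\Delta$ at $0$ whose boundary contains the critical point, and let $\nu$ be any real number with $\theta+\nu\notin\Z$. Then there are a compact neighborhood $N$ of $\overline\Delta$ and a quasiconformal homeomorphism $h:\EC\to\EC$ such that
\[
h\circ f_\theta=F_{\theta,\nu}\circ h\quad\text{on}\quad
\Lambda=\{z: f_\theta^n(z)\in N\text{ for all }n\geqslant1\}.
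\]
The map $h$ sends $\Delta$ conformally onto the Siegel disk of $F_{\theta,\nu}$ at $0$, and it sends the critical point to a critical point.
\end{thmx}

For bounded type, conjugacies of this kind go back to \cite{McM98}. An equivariant quasiconformal identification of neutral invariant sets with polynomial ones is predicted in greater generality in \cite[Conjecture 2.5]{DLL25}.

To prove Theorem \ref{thm:B}, we move the multiplier at infinity radially from $0$ to $e^{2\pi\ii\nu}$. The dilatation of the resulting deformation tends to infinity, but we show that the set $\Lambda$ moves with bounded Teichm\"uller speed. As in \cite{DH93,Eps99,Mak01}, we pair the velocity with quadratic differentials and push these forward. The new point is that the push-forwards are absolutely summable on a curve separating the two critical orbits, with a bound that is linear in the $L^1$ norm and independent of the location of the poles.

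Apart from classical results, the proofs use one external theorem, taken from the preprint \cite{DL25}. It is stated below as Theorem \ref{thm:DL}.

\subsection{Organization of the paper}

In \S\ref{sec:deform} we separate the two critical orbits along the radial deformation, prove the summability estimate, and deduce Theorem \ref{thm:B}.

In \S\ref{sec:contract} we enclose the postcritical set of $F_{\theta,\nu}$ in two invariant continua, and prove a shrinking property for the annulus between them.

In \S\ref{sec:proof} we construct the semiconjugacies, determine their fibers, and prove Theorem \ref{thm:A}.

Throughout, $G^n$ is the $n$th iterate of a map $G$, and $\MP(G)$ is the closure of the union of the forward orbits of its critical values. We write $\dist_{\EC}$ and $\dist_\C$ for spherical and Euclidean distance, and $\D(z,\rho)$ for a Euclidean disk.

\section{Deformation near Siegel disks}\label{sec:deform}

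In this section $\theta$ and $\nu$ are as in Theorem \ref{thm:B}. We put $\lambda=e^{2\pi\ii\theta}$, $\mu=e^{2\pi\ii\nu}$, $f=f_\theta$ and $c=-\lambda/2\in\partial\Delta$.

\subsection{The radial deformation}

Let
\[
F_r(z)=\frac{\lambda z+z^2}{1+r\mu z}.
\]
Then $F_0=f$ and $F_1=F_{\theta,\nu}$. The multipliers at $0$ and $\infty$ are $\lambda$ and $r\mu$, and $F_r^{-1}(0)=\{0,-\lambda\}$. For $|r|<1$, let $B_r$ be the basin of $\infty$.

Since $f$ is linearizable, $\theta$ is a Brjuno number. Hence all univalent maps $\D\to\C$ fixing $0$ with multiplier $\lambda$ have Siegel disks containing a common disk \cite{Yoc95}. In particular, the Siegel disk $\Delta_r$ of $F_r$ at $0$ contains a fixed neighborhood of $0$ for all complex $r$ near $1$. As $-\lambda\notin\Delta_r$, there is $\rho_0>0$ such that, for these $r$,
\begin{equation}\label{eq:rho}
F_r(\D(-\lambda,\rho_0))\subset\Delta_r\quad\text{and}\quad \D(-\lambda,\rho_0)\cap\Delta_r=\emptyset.
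\end{equation}

\begin{lem}\label{lem:deform}
There are quasiconformal homeomorphisms $h_r$ of $\EC$, fixing $0,-\lambda,\infty$ and depending holomorphically on $r\in\D\setminus(-1,0]$, with the following properties.
\begin{enumerate}
\item $h_r$ maps $K(f)$ onto $\EC\setminus B_r$, conjugates $f$ to $F_r$ there, and maps $\Delta$ conformally onto $\Delta_r$. The point $c_r=h_r(c)$ is critical, and the other critical point $c_r'$ lies in $B_r$.
\item The velocity $V_r=(\partial_rh_r)\circ h_r^{-1}$ is continuous on $\C$. Its distributional derivative $\overline\partial V_r$ belongs to $L^\infty$ and vanishes almost everywhere outside $B_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r_0=1/10$. For $|z|\geqslant10$ we have $|F_{r_0}(z)|\geqslant4|z|$. The critical points are $(-1\pm\sqrt{1-r_0\lambda\mu})/(r_0\mu)$, and the value at a critical point $z$ is $-z^2$. So exactly one critical value lies in $\D(0,10)$. Thus $F_{r_0}$ is quadratic-like over this disk, with filled Julia set $\EC\setminus B_{r_0}$. It has a Siegel fixed point with multiplier $\lambda$, so it is hybrid equivalent to $f$ \cite{DH85}. Let $h_{r_0}$ be a hybrid conjugacy from $f$ to $F_{r_0}$ near $K(f)$, extended to a quasiconformal map of $\EC$ fixing $\infty$.

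For $|\tau|<1$, the map $w\mapsto w|w|^{2\tau/(1-\tau)}$ has Beltrami coefficient $\tau w/\overline w$. It conjugates multiplication by $r_0\mu$ to multiplication by $r\mu$ when
\[
\frac{1+\tau}{1-\tau}=\frac{\log r}{\log r_0}.
\]
We use the principal logarithm to define $\tau=\tau(r)$. Pull the coefficient back to $B_{r_0}$ by the K{\oe}nigs map at $\infty$, and extend it by zero. Let $\Psi_r$ integrate it and fix $0,-\lambda,\infty$. The quadratic rational map $\Psi_r\circ F_{r_0}\circ\Psi_r^{-1}$ vanishes at $0$ and $-\lambda$, and has multipliers $\lambda$ and $r\mu$ at $0$ and $\infty$. It therefore equals $F_r$. Put $h_r=\Psi_r\circ h_{r_0}$. Then (a) holds. Holomorphic dependence and (b) follow from the Ahlfors--Bers theorem \cite{AB60}.
\end{proof}

Let $\kappa_r:B_r\to\C$ be the K{\oe}nigs map, with $\kappa_r(z)\sim1/z$ at $\infty$. Its local inverse extends univalently to a maximal round disk, and the boundary of the image contains a critical point in $B_r$ \cite[Lemma 8.5]{Mil06}. This point must be $c_r'$. Hence
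\[
\psi_r(w)=\kappa_r^{-1}\big(\kappa_r(c_r')\,w\big),\qquad w\in\D,
\]
is univalent in $w$ and holomorphic in $r$, and $F_r(\psi_r(w))=\psi_r(r\mu w)$. The set
\[
Z_r=\overline{\psi_r(\D)}\subset B_r
\]
is a forward invariant continuum containing $\infty$ and $c_r'$.

\subsection{Separation of the critical orbits}

An irrational number is \emph{eventually golden mean} if all but finitely many of its continued fraction coefficients equal $1$. Let $\alpha,\beta$ be two such numbers with $\alpha+\beta\notin\Z$. By \cite{YZ01}, the Siegel disks $\Delta^0\ni0$ and $\Delta^\infty\ni\infty$ of $F_{\alpha,\beta}$ are Jordan domains with disjoint closures, and each has a critical point on its boundary.

Consider sequences $\gamma_0,\dots,\gamma_n$ of arcs joining $\partial\Delta^0$ to $\partial\Delta^\infty$ outside the two disks, such that $F_{\alpha,\beta}$ maps $\gamma_{j+1}$ homeomorphically onto $\gamma_j$ and no two of the arcs cross (they are \emph{laminally disjoint} in the language of \cite{DL25}). The \emph{pulled-off constant} is the least $n$ for which there is no such sequence.

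\begin{thm}[{Dudko and Luo \cite[Theorem C]{DL25}}]\label{thm:DL}
For every $n$ there is $m(n)>0$ with the following property. If $\alpha,\beta$ are eventually golden mean, $\alpha+\beta\notin\Z$, and the pulled-off constant of $F_{\alpha,\beta}$ is at most $n$, then $\overline{\Delta^0}$ and $\overline{\Delta^\infty}$ are separated by an annulus of modulus at least $m(n)$.
\end{thm}

This is the case of the cited theorem in which the hyperbolic component is that of $z^2$ and the map has no attracting cycle. That theorem encloses the Siegel disks in pseudo-Siegel disks and bounds the arc degeneration of the complementary surface. Here the surface is an annulus, so this is an upper bound on the reciprocal of its modulus.

The passage to arbitrary neutral multipliers is treated in the introduction of \cite{DL25}. We include the argument in the form we need. For any real $\alpha,\beta$ with $\alpha+\beta\notin\Z$, let $\Delta^0$ be the Siegel disk of $F_{\alpha,\beta}$ at $0$, or the set $\{0\}$ if there is none. Define $\Delta^\infty$ in the same way.

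\begin{lem}\label{lem:torus}
For every $\varepsilon>0$ there is $d>0$ such that $\dist_{\EC}(\Delta^0,\Delta^\infty)\geqslant d$ whenever $\dist(\alpha+\beta,\Z)>\varepsilon$.
\end{lem}

\begin{proof}
First let $\alpha,\beta$ be eventually golden mean. Orient both Siegel boundaries so that they wind positively around $0$. Their rotation numbers are then $\alpha$ and $-\beta$. For arcs $\gamma_n,\dots,\gamma_0$ as above, the endpoints form an orbit segment on each boundary. The two segments have the same cyclic order, because the arcs do not cross.

The cyclic order of an orbit segment $x_0,\dots,x_n$ of an irrational rotation by $a\in(0,1)$ determines $\lfloor na\rfloor$. Indeed, this is the number of $j\in\{1,\dots,n-1\}$ for which the positive arc from $x_j$ to $x_{j+1}$ contains $x_0$. Hence the fractional parts of $\alpha$ and $-\beta$ differ by less than $1/n$, and $n<1/\varepsilon$. Theorem \ref{thm:DL} now gives a separating annulus of definite modulus. The critical points lie in $\{1/3\leqslant|z|\leqslant3\}$, so both disks have definite spherical diameter. Their distance is therefore at least some $d=d(\varepsilon)>0$.

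In general, approximate $(\alpha,\beta)$ by eventually golden mean pairs, and let $E^0,E^\infty$ be Hausdorff limits of the closed Siegel disks. These are forward invariant continua at distance at least $d$, and each contains a critical point. So their union contains $\MP(F_{\alpha,\beta})$. If $\Delta^0$ is a Siegel disk, its boundary is a connected subset of the postcritical set. This boundary meets $E^0$, because $E^0$ joins $0$ to a critical point. Thus $\partial\Delta^0\subset E^0$, and this also holds when $\Delta^0=\{0\}$. Likewise $\partial\Delta^\infty\subset E^\infty$. Since $\Delta^0$ and $\Delta^\infty$ are disjoint, the lemma follows.
\end{proof}

In the presence of an attracting cycle, the constant in \cite[Theorem C]{DL25} depends on its multiplier. We obtain uniformity as $r\to1$ from a maximum principle. The idea of treating the linearization domain as a holomorphic function of the multiplier is due to Yoccoz \cite{Yoc95}.

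\begin{lem}\label{lem:radius}
The distance $\dist_{\EC}(\overline{\Delta}_r,Z_r)$ is bounded below by a positive constant for all $r\in\D$ near $1$.
\end{lem}

\begin{proof}
Let $\mathcal D=\D\cap\D(1,\varepsilon)$ and $I=\partial\D\cap\D(1,\varepsilon)$. Take $\varepsilon$ so small that \eqref{eq:rho} holds on $\overline{\mathcal D}$, and that Lemma \ref{lem:torus} applies to all $F_r$, $r\in I$, with the same $d$. Put $T(x)=1/(x+\lambda)$. Both $\Delta_r$ and $Z_r$ lie outside $\D(-\lambda,\rho_0)$. On the complement of this disk, $|T|\leqslant1/\rho_0$ and $|T(x)-T(y)|$ is comparable to $\dist_{\EC}(x,y)$.

For $z\in\Delta$ and $w\in\D$, the function
\[
u(r)=\log\frac{2/\rho_0}{|T(h_r(z))-T(\psi_r(w))|}
\]
is harmonic and nonnegative on $\mathcal D$. Fix $r_*\in\mathcal D$. Since $\overline\Delta_{r_*}$ and $Z_{r_*}$ are disjoint compact sets, $u(r_*)\leqslant M_1$ with $M_1$ independent of $z$ and $w$.

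Let $r\to r'\in I$. The families $T\circ h_r|_\Delta$ and $T\circ\psi_r$ are bounded, hence normal. A limit of $\psi_r$ is either the constant $\infty$ or a univalent map conjugating a rotation to $F_{r'}$. In both cases its image lies in the set $\Delta^\infty$ of $F_{r'}$. In the same way, a limit of $h_r|_\Delta$ has image in $\Delta^0$. By Lemma \ref{lem:torus}, $\limsup_{r\to r'}u(r)\leqslant M_0$, with $M_0$ independent of $r',z,w$.

Map $(\mathcal D,r_*)$ conformally onto $(\D,0)$, and write $u$ as the Poisson integral of a positive measure. The total mass is at most $M_1$. On the arc corresponding to $I$, the measure is at most $M_0$ times normalized length. For $r$ near $1$, the Poisson kernel is at most $1$ on the complementary arc. So $u\leqslant M_0+M_1$ on a neighborhood of $1$ in $\mathcal D$ that does not depend on $z$ or $w$.
\end{proof}

From now on $r$ is real. Put $Y=f^{-1}(\overline\Delta)$ and $Y_r=h_r(Y)=F_r^{-1}(\overline\Delta_r)$.

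\begin{lem}\label{lem:curve}
There are $r_1\in(1/2,1)$ and $L>1$ such that, for every $r\in[r_1,1)$, one can find a smooth Jordan curve $C_r\subset\D(0,L)$ and a point $z_r\in C_r$ as follows.
\begin{enumerate}
\item $C_r$ has length at most $L$, separates $Y_r$ from $Z_r$, and has Euclidean distance at least $1/L$ from both.
\item The sets $F_r^{-n}(\D(z_r,1/L))$, $n\geqslant0$, are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to show that every sequence $r\to1$ has a subsequence along which one curve, one point and one constant work. The sets $Y_r$ and $F_r^{-1}(Z_r)\supset Z_r$ are connected, since each is the preimage of a continuum containing a critical value. Their distance is bounded below, by Lemma \ref{lem:radius} and the uniform convergence $F_r\to F_1$. Along a subsequence they converge to disjoint continua, the first containing $0$ and $-\lambda$, the second containing $\infty$ and $-1/\mu$. Choose a smooth Jordan curve $C$ separating these continua.

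We claim that $C$ meets $J(F_1)$. The Julia set of a quadratic rational map is connected or totally disconnected \cite{Mil93}, and $F_1$ has a Siegel disk, so $J(F_1)$ is connected. If $C$ missed it, one side of $C$ would lie in a single Fatou component. That component would contain a neutral fixed point together with its other preimage. This is impossible, since the component would be a Siegel disk.

After a small perturbation, $C$ therefore passes through a point $z_*$ with $F_1^k(z_*)=-\lambda$ for some $k$. Take a disk $D$ centered at $z_*$ such that $F_r^k(D)\subset\D(-\lambda,\rho_0)$ for $r$ near $1$. By \eqref{eq:rho}, each point of $F_r^{-n}(D)$ first enters $\Delta_r$ at time $n+k+1$. These sets are thus pairwise disjoint.
\end{proof}

\subsection{Push-forwards of quadratic differentials}

We identify a quadratic differential $q(z)\,dz^2$ with the function $q$, and write $\|q\|=\int_\C|q|\,dA$. A rational function is integrable exactly when its poles are simple and it is $O(|z|^{-3})$ at infinity. If $G$ is a rational map fixing $\infty$, then the push-forward of such a function,
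\[
G_*q(z)=\sum_{G(w)=z}\frac{q(w)}{G'(w)^2},
\]
is again rational and integrable. Its poles are critical values of $G$ or images of poles of $q$. For every measurable set $E$,
\begin{equation}\label{eq:mass}
\int_E|G_*^nq|\,dA\leqslant\int_{G^{-n}(E)}|q|\,dA.
\end{equation}

The next lemma refines the classical area argument for the convergence of a Poincar\'e series.

\begin{lem}[Summability]\label{lem:sum}
Let $G$ be a rational map of degree at least two fixing $\infty$. Let $Z\subset\EC$ be a compact forward invariant set containing $\infty$ and the critical values. Let $C\subset\C$ be a curve of length at most $L$ with $\dist_\C(C,Z)\geqslant\rho>0$. Suppose that, for some $z_0\in C$ and $D=\D(z_0,\rho/2)$, the sets $G^{-n}(D)$, $n\geqslant0$, are pairwise disjoint. Then every integrable rational function $q$ with poles in $Z$ satisfies
\[
\sum_{n\geqslant0}|G_*^nq(z)|\leqslant M\|q\|\qquad\text{for all }z\in C,
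\]
where $M$ depends only on $L$ and $\rho$.
\end{lem}

\begin{proof}
Put $\delta(w)=\dist_\C(w,Z)$. Let $k$ be the distance on $\C\setminus Z$ defined by the metric $|dw|/\delta(w)$, with $k=\infty$ between different components. Since $\delta$ is $1$-Lipschitz,
\begin{equation}\label{eq:qh}
k(w,w')\leqslant t\quad\Longrightarrow\quad e^{-t}\leqslant\frac{\delta(w')}{\delta(w)}\leqslant e^t\quad\text{and}\quad|w-w'|\leqslant e^t\delta(w).
\end{equation}
Set $\ell=8(L+\rho)/\rho$ and $q^*(w)=\sup\{|q(w')|:k(w,w')<\ell\}$.

\medskip
\textbf{Step 1} (A maximal inequality). Suppose $k(w,w')<\ell$. The function $q$ is holomorphic on $\D(w',\delta(w')/2)$, and every point of this disk is within $k$-distance $1$ of $w'$. The mean value inequality and \eqref{eq:qh} give
\[
q^*(w)\leqslant\frac{4e^{2\ell}}{\pi\delta(w)^2}\int_{k(w,u)\leqslant\ell+1}|q(u)|\,dA(u).
\]
For fixed $u$, \eqref{eq:qh} shows that the integral of $\delta(w)^{-2}$ over $\{w:k(w,u)\leqslant\ell+1\}$ is at most $\pi e^{4\ell+4}$. By Fubini's theorem,
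\begin{equation}\label{eq:max}
\int_{\C\setminus Z}q^*\,dA\leqslant4e^{6\ell+4}\|q\|.
\end{equation}

\textbf{Step 2} (Summing over inverse branches). Fix $z\in C$ and an arc of $C$ from $z_0$ to $z$. Analytic continuation along the arc matches the branches $\chi$ of $G^{-n}$ on $D$ bijectively with those at $z$.

Join $w\in D$ to $z$ by the segment $[w,z_0]$ followed by the arc. This path has length less than $L+\rho$. At each of its points $\zeta$, the branch $\chi$ is univalent on $\D(\zeta,\rho/2)$, and it omits $Z$ because $Z$ is forward invariant. By Koebe's theorems,
\[
|\chi''(\zeta)/\chi'(\zeta)|\leqslant8/\rho\quad\text{and}\quad|\chi'(\zeta)|/\delta(\chi(\zeta))\leqslant8/\rho.
\]
Integrating along the path, we get $|\chi'(z)|\leqslant e^\ell|\chi'(w)|$ and $k(\chi(w),\chi(z))<\ell$. Averaging over $w\in D$ yields
\[
|q(\chi(z))|\,|\chi'(z)|^2\leqslant\frac{e^{2\ell}}{\area(D)}\int_{\chi(D)}q^*\,dA.
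\]
The sets $\chi(D)$, for all $n$ and all branches, are pairwise disjoint. Summing and applying \eqref{eq:max} proves the lemma.
\end{proof}

We now use this estimate to bound the velocity $V_r$. Let $r_1$ and $L$ be as in Lemma \ref{lem:curve}.

\begin{lem}\label{lem:speed}
There is $M>0$ with the following property. Let $r\in[r_1,1)$, and let $\Lambda$ be a compact forward invariant set of $f$ with $Y\subset\Lambda\subset K(f)$. Put $\Lambda_r=h_r(\Lambda)$ and assume that
\begin{equation}\label{eq:close}
\dist_\C(x,Y_r)\leqslant1/(2L)\qquad\text{for all }x\in\Lambda_r.
\end{equation}
Then every integrable rational function $q$ with poles in $\Lambda_r$ satisfies
\[
\Big|\sum_{x\in\Lambda_r}V_r(x)\Res_xq\Big|\leqslant M\|q\|.
\]
\end{lem}

\begin{proof}
Write $G=F_r$, $\dot G=\partial_rF_r$, $V=V_r$ and $C=C_r$. Let $U$ be the bounded domain enclosed by $C$. Then $\Lambda_r\subset U$ and $Z_r\cap\overline U=\emptyset$. For an integrable rational function $q$ with poles in $Z=\Lambda_r\cup Z_r$, put
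\[
a(q)=\sum_{x\in\Lambda_r}V(x)\Res_xq.
\]
This class of functions is preserved by $G_*$, and Lemma \ref{lem:sum} applies to it with $\rho=1/(2L)$. The function
\[
\xi(z)=\frac{\dot G(z)}{G'(z)}=-\frac{z^2(z+\lambda)}{r(z-c_r)(z-c_r')}
\]
is bounded on $C$ in terms of $L$.

\medskip
\textbf{Step 1} (One push-forward). We claim that
\begin{equation}\label{eq:step}
a(G_*q)-a(q)=\frac1{2\pi\ii}\oint_Cq\,\xi\,dz.
\end{equation}
The residue of $G_*q$ at a point $y\in\Lambda_r$ is the sum of the residues of $q/G'$ at the preimages $x$ of $y$. A nonzero term comes from a pole of $q$ or a critical point, hence from a point of $Z$. Since $Z_r$ is forward invariant and disjoint from $\Lambda_r$, that point lies in $\Lambda_r$. Thus
\[
a(G_*q)=\sum_{x\in\Lambda_r}V(G(x))\Res_x(q/G').
\]
Differentiating $h_r\circ f=F_r\circ h_r$ in $r$ gives $V(G(x))=\dot G(x)+G'(x)V(x)$ for $x\in\Lambda_r$. Consequently the function
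\[
z\longmapsto\frac{V(G(x))-\dot G(z)}{G'(z)}
\]
is holomorphic at $x$, with value $V(x)$. This is immediate for $x\neq c_r$. At $x=c_r$ the numerator vanishes, and the value is $-\dot G'(c_r)/G''(c_r)=\partial_rc_r=V(c_r)$. As $q$ has only simple poles, it follows that
\[
V(G(x))\Res_x(q/G')=V(x)\Res_xq+\Res_x(q\xi).
\]
Summing over $x$ and applying the residue theorem gives \eqref{eq:step}.

\medskip
\textbf{Step 2} (The limit). Put $q_n=G_*^nq$. By the Cauchy--Pompeiu formula and Lemma \ref{lem:deform}(b),
\[
a(q_n)=\frac1{2\pi\ii}\oint_Cq_nV\,dz-\frac1\pi\int_{U\cap B_r}q_n\,\overline\partial V\,dA.
\]
Keep $r$ fixed and let $n\to\infty$. The first term tends to $0$, since $\sum_n\int_C|q_n|\,|dz|$ is finite by Lemma \ref{lem:sum}. By \eqref{eq:mass}, the second term is bounded by
\[
\|\overline\partial V\|_\infty\int_{G^{-n}(U\cap B_r)}|q|\,dA.
\]
Every orbit in $B_r$ tends to $\infty$, so it visits $U$ finitely often. The last integral therefore tends to $0$ by dominated convergence. Hence $a(q_n)\to0$, and \eqref{eq:step} gives
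\[
a(q)=-\frac1{2\pi\ii}\sum_{n\geqslant0}\oint_Cq_n\,\xi\,dz.
\]
The right side no longer involves $V$. By Lemma \ref{lem:sum}, it is at most $M\|q\|$ in absolute value, with $M$ depending only on $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $M$ be given by Lemma \ref{lem:speed}, and let $\mathcal Q$ be the compact family of $e^{2\pi M}$-quasiconformal homeomorphisms of $\EC$ fixing $0,-\lambda,\infty$. By equicontinuity, there is a compact neighborhood $N\subset\C$ of $\overline\Delta$ such that
\begin{equation}\label{eq:N}
\dist_\C\big(\Theta(h_{r_1}(z)),\Theta(Y_{r_1})\big)\leqslant1/(4L)\qquad\text{for all }z\in f^{-1}(N),\ \Theta\in\mathcal Q.
\end{equation}
The set $\Lambda$ in the statement is compact and forward invariant, and $Y\subset\Lambda\subset K(f)\cap f^{-1}(N)$.

Suppose that \eqref{eq:close} holds for all parameters in $[r_1,r]$. We claim that
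\begin{equation}\label{eq:Theta}
h_r=\Theta_r\circ h_{r_1}\text{ on }\Lambda,\qquad\text{for some }\Theta_r\in\mathcal Q.
\end{equation}
Let $E\subset\Lambda$ be a finite set containing $0,-\lambda,c$. The maps $h_s\circ h_{r_1}^{-1}$, $s\in[r_1,r]$, define a smooth path in the Teichm\"uller space of $\C\setminus h_{r_1}(E)$. Its speed is the supremum of $|\int q\,\overline\partial V_s\,dA|$ over the rational functions $q$ with poles in $h_s(E)$ and $\|q\|=1$; see \cite[Chapter 6]{Hub06}. Since $\infty$ does not move, this integral equals $-\pi\sum_xV_s(x)\Res_xq$. By Lemma \ref{lem:speed}, the path has length at most $\pi M$. So some element of $\mathcal Q$ agrees with $h_r\circ h_{r_1}^{-1}$ on $h_{r_1}(E)$. Letting $E$ increase to a dense subset of $\Lambda$ and using the compactness of $\mathcal Q$, we obtain \eqref{eq:Theta}.

By \eqref{eq:N} and \eqref{eq:Theta}, inequality \eqref{eq:close} then holds at $r$ with $1/(4L)$ in place of $1/(2L)$, so it persists slightly beyond $r$. It is a closed condition, and it holds at $r_1$. Therefore \eqref{eq:close} and \eqref{eq:Theta} hold for all $r\in[r_1,1)$.

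Choose a sequence $s_j\to1$ along which $\Theta_{s_j}$ converges to some $\Theta\in\mathcal Q$, and put $h=\Theta\circ h_{r_1}$. Then
\begin{equation}\label{eq:limit}
h_{s_j}\to h\quad\text{uniformly on }\Lambda.
\end{equation}
So $h\circ f=F_1\circ h$ on $\Lambda$, the map $h$ is conformal on $\Delta$, and $h(c)$ is critical. Finally, $h(\Delta)$ is an invariant subdisk of the Siegel disk $\Delta_1$. It has a critical point on its boundary, so it is all of $\Delta_1$.
\end{proof}

\section{Contraction near Siegel and parabolic cores}\label{sec:contract}

In the rest of the paper, $\theta$ and $\nu$ are as in Theorem \ref{thm:A} and $F=F_{\theta,\nu}$. We work at the fixed point $0$, with $f=f_\theta$, $\lambda=e^{2\pi\ii\theta}$, $c=-\lambda/2$ and $v=f(c)$. The map $z\mapsto1/z$ conjugates $F_{\theta,\nu}$ to $F_{\nu,\theta}$, so every construction has a counterpart for $f_\nu$ at $\infty$. Let $\sigma$ be the M\"obius involution with $F\circ\sigma=F$. Its fixed points are the critical points of $F$.

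\subsection{Cores of the fixed points}

We define a continuum $X\subset K(f)$ and a homeomorphism $h$ from $X$ onto a continuum $X^0$, which we call the \emph{core} of $F$ at $0$.

\medskip
\textbf{Case 1}: $\theta$ is irrational. Since $J(f)$ is locally connected, $f$ has a Siegel disk $\Delta$ bounded by a Jordan curve through $c$. This is a theorem of Douady and Sullivan; see \cite[\S18]{Mil06}. We put $X=\overline\Delta$, take $h$ from Theorem \ref{thm:B}, and put $X^0=h(X)$.

\medskip
\textbf{Case 2}: $\theta$ is rational, with denominator $p\geqslant1$. Each cycle of immediate parabolic basins contains a critical point. One critical point of $F$ is attracted to $\infty$ if $\nu$ is rational, and one lies in $J(F)$ by Case 1 if $\nu$ is irrational. So each of the maps $G=f$ and $G=F$ has exactly one cycle of $p$ immediate basins at $0$, and this cycle contains exactly one critical point.

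Let $B$ be the basin of the cycle containing the corresponding critical value $v_G$. This is the only critical value of $G^p:B\to B$. Let $\Phi:B\to\C$ be the Fatou coordinate, with $\Phi\circ G^p=\Phi+1$ and $\Phi(v_G)=0$. Its inverse $\psi_G$, defined on a right half-plane, extends by the equation $G^p(\psi_G(w))=\psi_G(w+1)$ to the half-plane $\re w>-1$. We have $\psi_G(0)=v_G$, since otherwise it would extend to a univalent map $\C\to B$. Put
\[
Q_G=\psi_G(\{\re w\geqslant-1/2\})\cup\{0\}.
\]
The sets $G^j(Q_G)$, $0\leqslant j<p$, are closed Jordan domains meeting only at $0$. Each has opening angle $\pi/p$ about an attracting direction, so each of the $p$ \emph{gaps} between them contains one repelling direction \cite[\S10]{Mil06}. Define
\[
X=\bigcup_{j=0}^{p-1}f^j(Q_f),\qquad X^0=\bigcup_{j=0}^{p-1}F^j(Q_F),\qquad h(f^j(\psi_f(w)))=F^j(\psi_F(w)),
\]
and $h(0)=0$. Since the multipliers at $0$ agree, $h$ preserves the cyclic order of the petals.

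\medskip
In both cases $X$ and $X^0$ are forward invariant, $h$ conjugates $f|_X$ to $F|_{X^0}$, and $h$ is conformal in the interior. Moreover, $v^0=h(v)$ is a critical value of $F$, and $\Int K(f)=\bigcup_nf^{-n}(\Int X)$.

The core $X^\infty$ at $\infty$ is defined in the same way. The two cores are disjoint. For two Siegel disks this is Lemma \ref{lem:torus}. Otherwise, note that a parabolic core lies in its own basin except for the fixed point, and that neither core contains the fixed point of the other. Thus each core contains one critical value, and $\MP(F)\subset X^0\cup X^\infty$.

\subsection{The annulus between the cores}

Put
\[
\Omega=\EC\setminus(X^0\cup X^\infty)\quad\text{and}\quad\Omega_n=F^{-n}(\Omega).
\]
These are nested annuli separating the cores, and $F:\Omega_{n+1}\to\Omega_n$ is a double covering. Let
\[
\Pi:S=\{w:0<\im w<m\}\to\Omega
\]
be a holomorphic universal covering with deck group generated by $w\mapsto w+1$, chosen so that horizontal lines wind positively around $X^0$. By Carath\'eodory's theorem, $\Pi$ extends continuously to $\overline S$. The induced map $\overline S/\Z\to\overline\Omega$ is one-to-one, except that the fixed point of a parabolic core has one preimage for each gap. Let $\partial^0S$ be the boundary line lying over $\partial X^0$.

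For a continuous finite-to-one map between compact metric spaces, connected sets with small image have uniformly small diameter. This gives the following principle.
\begin{itemize}
\item[($*$)] A connected set $E\subset\overline S$ is uniformly small if $\Pi(E)$ is small, and a connected set $E\subset\EC$ is uniformly small if $F(E)$ is small.
\end{itemize}

The map $F\circ\Pi:\Pi^{-1}(\Omega_1)\to\Omega$ is also a universal covering. So there is a conformal isomorphism $g:S\to\Pi^{-1}(\Omega_1)$ with
\begin{equation}\label{eq:g}
F\circ\Pi\circ g=\Pi,\qquad g(w+2)=g(w)+1,\qquad\Pi(g(w+1))=\sigma(\Pi(g(w))).
\end{equation}
By ($*$), $g$ is uniformly continuous, so it extends to a continuous self-map of $\overline S$. Since $g(w)-w/2$ is periodic, there is $C_0$ such that
\begin{equation}\label{eq:linear}
|\re g^n(w)-2^{-n}\re w|\leqslant C_0\qquad\text{for all }w\in\overline S,\ n\geqslant0.
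\end{equation}
Put $\Pi_n=\Pi\circ g^n$. This map has period $2^n$, it covers $\Omega_n$, and $F\circ\Pi_{n+1}=\Pi_n$.

We next compare $f$ with $F$ by lifting a homeomorphism, as in the Rees--Shishikura construction \cite{Shi00}. Put $X_n=f^{-n}(X)$.

\begin{lem}\label{lem:H}
There is a continuous family of maps $H_s:\C\to\EC\setminus X^\infty$, $s\geqslant0$, such that
\begin{enumerate}
\item $F\circ H_{s+1}=H_s\circ f$, $H_s=h$ on $X$, and $H_s(\C\setminus X)\subset\Omega$;
\item for each integer $n\geqslant0$, $H_n$ is an orientation preserving homeomorphism onto $\EC\setminus F^{-n}(X^\infty)$, and $H_s=H_n$ on $X_n$ for all $s\geqslant n$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $h|_X$ preserves orientation and, in the parabolic case, the cyclic order at $0$. So it extends to an orientation preserving homeomorphism $H_0:\C\to\EC\setminus X^\infty$. Over these two disks, $f$ and $F$ are double coverings branched only over $v$ and $v^0=H_0(v)$. Hence $H_0$ has two homeomorphic lifts. Let $H_1$ be the one fixing $0$. Since $X\setminus\{c\}$ is connected, uniqueness of lifts gives $H_1=h$ on $X$.

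Lift $H_1\circ H_0^{-1}:\Omega\to\Omega_1$ to a map $e:S\to S$ commuting with $w\mapsto w+1$. By ($*$), it extends continuously to $\partial^0S$, where $\Pi\circ e=\Pi$. On this line, $e(w)-w$ is an integer outside a discrete set, so it is constant. We choose the lift for which the constant is $0$. For $0\leqslant s\leqslant1$, put $H_s=h$ on $X$ and
\[
H_s(z)=\Pi\big((1-s)w+s\,e(w)\big)\qquad\text{if }H_0(z)=\Pi(w),\ w\in S.
\]
This is a homotopy from $H_0$ to $H_1$.

Suppose that the family has been defined up to an integer time $n\geqslant1$. For $s\in[n-1,n]$, the map $H_s\circ f$ omits both critical values of $F$ on $\C\setminus\{c\}$. Lift this homotopy by $F$, starting from $H_n$, and extend it continuously to $c$. This defines $H_{s+1}$. The path traced by $z$ is constant if $f(z)\in X$, and it lies in $\Omega_1\subset\Omega$ otherwise, so (a) persists. Being a continuous lift of $H_n$, the map $H_{n+1}$ is one of its two homeomorphic lifts. The last assertion of (b) holds because constant paths have constant lifts.
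\end{proof}

In particular $H_n(X_n)=F^{-n}(X^0)$. In the Siegel case we need to know that $H_n$ is compatible with Theorem \ref{thm:B}.

\begin{lem}\label{lem:agree}
If $\theta$ is irrational, then $H_n=h$ on $X_n\cap\Lambda$ for every $n\geqslant0$.
\end{lem}

\begin{proof}
Each $X_n$ is a locally connected continuum. The point $v$ is not critical for $f^n$, and $f^n:X\to X$ is a homeomorphism, so $X_n$ coincides with $X$ near $v$. Since $X\setminus\{v\}$ is connected, so is $X_n\setminus\{v\}$.

By \eqref{eq:limit}, it suffices to show that $h_{s_j}\to H_n$ uniformly on $X_n$. This holds for $n=0$. Assume it for some $n$. If $E\subset X_{n+1}$ is a small continuum, then $F_{s_j}(h_{s_j}(E))=h_{s_j}(f(E))$ is small. As $F_{s_j}\to F$ uniformly, ($*$) shows that the maps $h_{s_j}$ are equicontinuous on $X_{n+1}$.

Any limit $h'$ satisfies $F\circ h'=H_n\circ f=F\circ H_{n+1}$. Both $h'$ and $H_{n+1}$ fix $0$ and intertwine the deck involution of $f$ with $\sigma$. So the set where they agree in $X_{n+1}\setminus\{c\}$ is nonempty, open, closed and a union of fibers of $f$. Its image under $f$ is then all of the connected set $X_n\setminus\{v\}$. Hence $h'=H_{n+1}$.
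\end{proof}

\subsection{The shrinking property}

\begin{lem}\label{lem:equi}
The maps $\Pi_n$, $n\geqslant0$, are uniformly equicontinuous on $\partial S$.
\end{lem}

\begin{proof}
By symmetry it is enough to treat $\partial^0S$. Let $\varepsilon>0$. For an interval $I\subset\partial^0S$, the sets $A_n=\Pi_n(I)$ are connected and $F(A_{n+1})=A_n$. We must show that they all have spherical diameter less than $\varepsilon$ when $I$ is short enough.

On a disk disjoint from $\MP(F)$, the inverse branches of all iterates omit $\MP(F)$, so they form a normal family. This has the following consequence.
\begin{itemize}
\item[($**$)] For every $d>0$ there is $\delta(d)>0$ such that, if $A_k$ has diameter less than $\delta(d)$ and contains a point at distance at least $d$ from $\MP(F)$, then $A_n$ has diameter less than $\varepsilon$ for all $n\geqslant k$.
\end{itemize}

\textbf{Step 1} (The parabolic case). Suppose that $\theta$ is rational. Then $\partial X^0\cap\MP(F)=\{0\}$ and $-\lambda\notin\MP(F)$. Put $d=\frac12\dist_{\EC}(-\lambda,\MP(F))$. Choose a disk $U$ about $0$, of diameter less than $\varepsilon$, such that $F^{-1}(U)$ has two components and the component $U''$ containing $-\lambda$ has diameter less than $\min\{d,\delta(d)\}$.

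Near $0$, the set $\partial X^0\setminus\{0\}$ lies in repelling petals. So there is an open neighborhood $U'\subset U$ of $0$ such that all iterates of the local inverse of $F$ map $\partial X^0\cap U'$ into $U$. If $A_0\subset U'$, then the sets $A_n$ stay in $U$ until one of them, if any, lies in $U''$. From then on ($**$) applies. If $A_0\not\subset U'$, then $A_0$ meets the compact set $\partial X^0\setminus U'$, which is disjoint from $\MP(F)$. In this case ($**$) applies with $k=0$ once $I$ is short.

\medskip
\textbf{Step 2} (The Siegel polynomial). Suppose that $\theta$ is irrational. On $S\cup\partial^0S$ define $\alpha_n=H_n^{-1}\circ\Pi_n$. Then $f\circ\alpha_{n+1}=\alpha_n$, and $\alpha_0$ induces a homeomorphism from $(S\cup\partial^0S)/\Z$ onto $\C\setminus\Delta$.

Let $R$ be an external ray landing at $v$. The slit annulus $\C\setminus(\Delta\cup\overline R)$ lifts homeomorphically under $\alpha_0$ to sets $W_k$, $k\in\Z$, which meet $\partial^0S$ in consecutive open unit intervals $I_k$. On the simply connected domain $\C\setminus(K(f)\cup R)$, the map $\alpha_n\circ(\alpha_0|_{W_k})^{-1}$ is a branch of $f^{-n}$. Its image is therefore the union of the external rays with angles in an interval of length $2^{-n}$.

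Every point of $\partial\Delta\setminus\{v\}$ is a limit of points of that domain. By continuity, $\alpha_n(I_k)$ lies in the image, under the Carath\'eodory loop of $f$, of a closed interval of length $2^{-n}$. Its diameter thus tends to $0$ as $n\to\infty$, uniformly in $k$. Each $\alpha_n$ is continuous and periodic, so the maps $\alpha_n$ are uniformly equicontinuous on $\partial^0S$.

\medskip
\textbf{Step 3} (Transfer to $F$). The set $h(f^{-1}(X))\subset F^{-1}(X^0)$ is disjoint from $X^\infty$. Shrinking the neighborhood $N$ in Theorem \ref{thm:B}, we may assume that $h(\Lambda)\cap X^\infty=\emptyset$. Since $h$ is injective, the compact set $h(\Lambda\setminus\Int N)$ misses both cores. Let $d>0$ be a lower bound for its distance from $\MP(F)$.

Let $k\geqslant1$ be the first index with $\alpha_k(I)\not\subset N$, or $k=\infty$ if there is none. For every integer $n\leqslant k$ we have $\alpha_n(I)\subset X_n\cap\Lambda$, so $A_n=h(\alpha_n(I))$ by Lemma \ref{lem:agree}. By Step 2 and the uniform continuity of $h$, all these sets have diameter less than $\min\{\varepsilon,\delta(d)\}$ when $I$ is short. If $k<\infty$, then $A_k$ meets $h(\Lambda\setminus\Int N)$, and ($**$) covers all $n\geqslant k$.
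\end{proof}

\begin{prop}\label{prop:shrink}
For every $M>0$, the quantity
\[
\varepsilon_n(M)=\sup\big\{\dist_{\EC}(\Pi_n(w),\Pi_n(w')):w,w'\in\overline S,\ |\re(w-w')|\leqslant M\big\}
\]
tends to $0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Use a M\"obius coordinate in which $\overline\Omega$ is bounded. The maps $\Pi_n$ are then uniformly bounded holomorphic functions, continuous on $\overline S$. By Lemma \ref{lem:equi} and the Poisson formula for the strip, they are uniformly equicontinuous on $\overline S$. If the proposition fails, there are strictly increasing $n_j$ and integers $k_j$ such that $\Pi_{n_j}(\,\cdot+k_j)$ converges locally uniformly on $\overline S$ to a nonconstant function, holomorphic in $S$.

The point $-\lambda$ lies in $\Omega$ and maps to $0$, which is in the closure of $\Int X^0$. So there is an open disk $D\subset S$ with $\Pi(D)\subset\Omega\setminus\Omega_1$. The sets $\Pi_{n_j}(D+k_j)\subset\Omega_{n_j}\setminus\Omega_{n_j+1}$ are pairwise disjoint. By Hurwitz's theorem, however, they contain a common point for all large $j$. This is a contradiction.
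\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proof}

We now use Proposition \ref{prop:shrink} to construct the two semiconjugacies. We then identify their fibers by counting external angles.

\subsection{The semiconjugacies}

By \eqref{eq:linear}, the point $g^{n+k}(2^{n+k}t)$ lies in the image under $g^n$ of the rectangle $\{w\in\overline S:|\re w-2^nt|\leqslant C_0\}$. These images shrink uniformly, by Proposition \ref{prop:shrink} and ($*$). So
\[
\widetilde\Gamma(t)=\lim_{n\to\infty}g^n(2^nt)\in\overline S
\]
exists uniformly in $t\in\R$. It is continuous, and
\begin{equation}\label{eq:tilde}
\widetilde\Gamma(t+1)=\widetilde\Gamma(t)+1,\qquad\widetilde\Gamma(t)=g(\widetilde\Gamma(2t)),\qquad|\re\widetilde\Gamma(t)-t|\leqslant C_0.
\end{equation}
By \eqref{eq:g}, the loop $\Gamma=\Pi\circ\widetilde\Gamma:\T\to\overline\Omega$ satisfies
\begin{equation}\label{eq:Gamma}
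F(\Gamma(t))=\Gamma(2t)\quad\text{and}\quad\Gamma(t+1/2)=\sigma(\Gamma(t)).
\end{equation}
Put $\MU^0=\bigcup_nF^{-n}(\Int X^0)$ and $\MU^\infty=\bigcup_nF^{-n}(\Int X^\infty)$. These sets are disjoint, and each is a union of Fatou components. Let $\eta_\theta,\eta_\nu$ be the Carath\'eodory loops of $f_\theta,f_\nu$.

\begin{lem}\label{lem:semi}
There are continuous semiconjugacies $\phi_\theta:K(f_\theta)\to\EC$ and $\phi_\nu:K(f_\nu)\to\EC$ from the polynomials to $F$ such that
\begin{enumerate}
\item they map the interiors conformally onto $\MU^0$ and $\MU^\infty$ respectively;
\item $\phi_\theta(\eta_\theta(t))=\Gamma(t)=\phi_\nu(\eta_\nu(-t))$ for all $t\in\T$.
\end{enumerate}
Moreover, $\Gamma(\T)=\EC\setminus(\MU^0\cup\MU^\infty)=J(F)$.
\end{lem}

\begin{proof}
Define the \emph{width} of a path in $\Omega$ as the oscillation of the real part of a lift to $S$. We use two facts.
\begin{itemize}
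\item A uniformly equicontinuous family of paths, defined on a bounded interval, has bounded width. This follows from ($*$) by subdividing the interval.
\item A lift by $F^n$ of a path of width at most $M$ has width at most $2^{-n}M+2C_0$ and diameter at most $\varepsilon_n(M)$. Indeed, it is the image under $\Pi_n$ of a lift of that path to $S$.
\end{itemize}

\textbf{Step 1} (Convergence). For $z\in K(f)\setminus X$, let $\tau_z(s)=H_s(z)$. Let $M_n$ be the supremum over $z$ of the widths of $\tau_z|_{[0,n]}$. The first fact gives $M_1<\infty$. The path $\tau_z|_{[1,n+1]}$ is constant or is a lift by $F$ of $\tau_{f(z)}|_{[0,n]}$. So $M_{n+1}\leqslant M_1+M_n/2+2C_0$, and hence $M_n\leqslant M:=2M_1+4C_0$ for all $n$.

For $n'>n$, the path $\tau_z|_{[n,n']}$ is constant or is a lift by $F^n$ of $\tau_{f^n(z)}|_{[0,n'-n]}$. Therefore
\[
\dist_{\EC}(H_n(z),H_{n'}(z))\leqslant\varepsilon_n(M)\qquad\text{for all }z\in K(f).
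\]
Thus $H_n$ converges uniformly on $K(f)$ to a continuous semiconjugacy $\phi_\theta$, with $\phi_\theta=H_n$ on $X_n$. Since $F^n\circ H_n=h\circ f^n$ on $X_n$, the homeomorphism $H_n$ maps $f^{-n}(\Int X)$ conformally onto $F^{-n}(\Int X^0)$. This proves (a) for $\phi_\theta$. The map $\phi_\nu$ is constructed in the same way.

\medskip
\textbf{Step 2} (Gluing). Let $\Xi$ be the inverse B\"ottcher map of $f$, and put
\[
\ell_s(t)=H_s\big(\Xi(\exp(2^{-s}+2\pi\ii t))\big).
\]
This is a continuous family of loops in $\Omega$, winding once positively around $X^0$, and $F(\ell_{s+1}(t))=\ell_s(2t)$. Lift it to a family $\widetilde\ell_s:\R\to S$. Then $\widetilde\ell_s(t+1)=\widetilde\ell_s(t)+1$, and $\widetilde\ell_{s+1}(t)=g(\widetilde\ell_s(2t)+k)$ for a constant integer $k$. By \eqref{eq:g}, replacing $\widetilde\ell_s$ with $\widetilde\ell_s-k$ makes this constant zero. Hence
\[
\ell_n(t)=\Pi_n(\widetilde\ell_0(2^nt)).
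\]
The function $\re\widetilde\ell_0(x)-x$ is bounded, so $\ell_n\to\Gamma$ by Proposition \ref{prop:shrink}.

On the other hand, $\ell_n(t)$ and $H_n(\eta_\theta(t))$ are the ends of the image under $H_n$ of a segment of an external ray. This image is a lift by $F^n$ of the path
\[
\rho\longmapsto H_0\big(\Xi(\exp(\rho+2\pi\ii\,2^nt))\big),\qquad0<\rho\leqslant1.
\]
These paths are uniformly equicontinuous, because $\Xi$ is continuous up to the unit circle. By the two facts, $\dist_{\EC}(\ell_n(t),H_n(\eta_\theta(t)))\to0$. So $\phi_\theta(\eta_\theta(t))=\Gamma(t)$.

The corresponding loops for $f_\nu$ wind positively around $X^\infty$. After the substitution $t\mapsto-t$ they wind positively around $X^0$, and the same argument gives $\phi_\nu(\eta_\nu(-t))=\Gamma(t)$.

\medskip
\textbf{Step 3} (The Julia set). The set $\Gamma(\T)$ is forward invariant and lies in $\overline\Omega$, so it misses $\MU^0\cup\MU^\infty$. Conversely, let $\zeta\notin\MU^0\cup\MU^\infty$. For every $n$ we have $\zeta\in F^{-n}(\overline\Omega)=\Pi_n(\overline S)$. Write $\zeta=\Pi_n(w)$ and $t=2^{-n}\re w$. By \eqref{eq:tilde}, the point $\Gamma(t)=\Pi_n(\widetilde\Gamma(2^nt))$ is within $\varepsilon_n(C_0)$ of $\zeta$. Hence $\zeta\in\Gamma(\T)$.

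In particular $J(F)\subset\Gamma(\T)$. Since $\Int K(f)$ is dense in $K(f)$, (a) and (b) show that $\Gamma(\T)\subset\partial\MU^0\subset J(F)$.
\end{proof}

\subsection{Fibers and ray equivalence}

In this subsection, a \emph{parabolic point} is one of the fixed points $0,\infty$ whose multiplier is a root of unity. Call a point \emph{exceptional} if it is a critical point of $F$ or the image of a parabolic point under $\sigma$.

\begin{lem}\label{lem:count}
If none of the points $F^n(\zeta)$, $n\geqslant0$, is exceptional, then $\zeta$ has at most as many preimages in $\T$ under $\Gamma$ as it has in $\overline S/\Z$ under $\Pi$.
\end{lem}

\begin{proof}
We first show that if $g(a)=g(b)$ and $x=\Pi(g(a))$ is not exceptional, then $a=b$. We have $\Pi(a)=\Pi(b)=F(x)$. If $F(x)$ is not a parabolic point, it follows that $b-a\in\Z$.

If $F(x)$ is a parabolic point, then $x=F(x)$. The points of $\Pi^{-1}(x)/\Z$ correspond to the gaps at $x$, and hence to the repelling directions. Suppose that $a$ corresponds to the direction $\mathbf u$. A short segment ending at $x$ in this direction lifts to a path in $S$ ending at $a$. The image of that path under $\Pi\circ g$ is the preimage of the segment that ends at $x$. So $g(a)$ corresponds to the direction obtained by dividing $\mathbf u$ by the multiplier. Since this operation permutes the directions, we again get $b-a\in\Z$.

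If $b-a$ were odd, \eqref{eq:g} would give $\sigma(x)=x$, and $x$ would be critical. So $b-a$ is even, and $(b-a)/2=g(b)-g(a)=0$.

Now suppose that $\widetilde\Gamma(s)=\widetilde\Gamma(t)$ lies over $\zeta$. By \eqref{eq:tilde} and what we have just shown, $\widetilde\Gamma(2^ns)=\widetilde\Gamma(2^nt)$ for all $n$. Then $2^n|s-t|\leqslant2C_0$ for all $n$, so $s=t$. Thus $\widetilde\Gamma$ induces an injection from $\Gamma^{-1}(\zeta)$ into $\Pi^{-1}(\zeta)/\Z$.
\end{proof}

\begin{lem}\label{lem:fiber}
If $\Gamma(s)=\Gamma(t)$, then $\eta_\theta(s)=\eta_\theta(t)$ or $\eta_\nu(-s)=\eta_\nu(-t)$.
\end{lem}

\begin{proof}
Put $\zeta=\Gamma(s)\in J(F)$. By \eqref{eq:Gamma}, angle doubling maps $\Gamma^{-1}(x)$ into $\Gamma^{-1}(F(x))$, and it does so injectively unless $x$ is critical. There are three cases.

\medskip
\textit{Case 1}: The orbit of $\zeta$ contains no critical point and no parabolic point. Then it contains no exceptional point, and $s=t$ by Lemma \ref{lem:count}.

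\medskip
\textit{Case 2}: The orbit of $\zeta$ contains a critical point. This point lies in $J(F)$, so it is on the boundary of a Siegel core. By symmetry, assume that $\theta$ is irrational and $F^n(\zeta)=h(c)$. No other point of the orbit is critical, because the cores are disjoint and $F$ acts on $\partial X^0$ as an irrational rotation. Case 1 applies to $v^0$, so $\Gamma^{-1}(\zeta)$ has at most two elements.

Since $\zeta\in F^{-n}(X^0)$, we have $\zeta=H_n(z)=\phi_\theta(z)$ for a point $z$ with $f^n(z)=c$. At least two external rays land at $z$, and their angles lie in $\Gamma^{-1}(\zeta)$ by Lemma \ref{lem:semi}. Hence $\Gamma^{-1}(\zeta)=\eta_\theta^{-1}(z)$.

\medskip
\textit{Case 3}: The orbit of $\zeta$ contains a parabolic point and no critical point. By symmetry, assume that $\theta$ is rational with denominator $p$, and that $F^n(\zeta)=0$. The fixed point $0$ is not exceptional, so $\Gamma^{-1}(0)$ has at most $p$ elements by Lemma \ref{lem:count}. The same then holds for $\Gamma^{-1}(\zeta)$.

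As before, $\zeta=\phi_\theta(z)$ for a point $z$ with $f^n(z)=0$. At least $p$ external rays of $f$ land at $0$ \cite[\S18]{Mil06}, and therefore at least $p$ land at $z$. Again $\Gamma^{-1}(\zeta)=\eta_\theta^{-1}(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\phi:K(f_\theta)\sqcup K(f_\nu)\to\EC$ be given by $\phi_\theta$ and $\phi_\nu$. By Lemma \ref{lem:semi}, $\phi$ is a continuous surjective semiconjugacy, conformal in the interiors, and it identifies ray equivalent points.

Conversely, suppose $\phi(z)=\phi(w)$. If this point lies in $\MU^0\cup\MU^\infty$, then $z=w$ by Lemma \ref{lem:semi}. Otherwise $z$ and $w$ lie in the Julia sets, so they are ray equivalent to points $\eta_\theta(s)$ and $\eta_\theta(t)$ with $\Gamma(s)=\Gamma(t)$. These two points are ray equivalent by Lemma \ref{lem:fiber}. Thus $F_{\theta,\nu}$ is a conformal mating of $f_\theta$ and $f_\nu$. Its Julia set $\Gamma(\T)$ is a continuous image of the circle, so it is locally connected.

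Let $G$ be another conformal mating, with semiconjugacy $\phi'$. The quotient maps $\phi$ and $\phi'$ have the same fibers, so $\phi'=\Psi\circ\phi$ for a homeomorphism $\Psi$ conjugating $F$ to $G$. This homeomorphism is conformal on the Fatou set, and in particular it preserves orientation.

We claim that the fixed points $\Psi(0)\neq\Psi(\infty)$ of $G$ have multipliers $e^{2\pi\ii\theta}$ and $e^{2\pi\ii\nu}$. At a Siegel point this follows from conformality. The image of a parabolic point attracts a cycle of Fatou components and lies on their boundaries, so it is parabolic. Its multiplier is determined by the cyclic permutation of these components, which $\Psi$ preserves. This proves the claim. Placing the two fixed points at $0$ and $\infty$ and rescaling, we bring $G$ to the form $F_{\theta,\nu}$.
\end{proof}

\begin{rmk}
Local connectivity is needed to define the mating, and the hypothesis $\theta+\nu\notin\Z$ cannot be dropped. For example, if $\nu=-\theta$ is irrational, a conformal mating would have two Siegel fixed points whose multipliers have product $1$. The normal form $F_{\theta,\nu}$ then has degree one, so no such quadratic rational map exists.
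\end{rmk}

\begin{thebibliography}{McM98}

\bibitem[AB60]{AB60} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. (2) \textbf{72} (1960), 385--404.

\bibitem[AY09]{AY09} M. Aspenberg and M. Yampolsky, \emph{Mating non-renormalizable quadratic polynomials}, Comm. Math. Phys. \textbf{287} (2009), 1--40.

\bibitem[Dou83]{Dou83} A. Douady, \emph{Syst\`emes dynamiques holomorphes}, Ast\'erisque \textbf{105--106} (1983), 39--63.

\bibitem[DH85]{DH85} A. Douady and J. H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 287--343.

\bibitem[DH93]{DH93} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem[DL25]{DL25} D. Dudko and Y. Luo, \emph{Sierpinski carpet hyperbolic components of disjoint type are bounded}, arXiv:2509.25658.

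\bibitem[DLL25]{DLL25} D. Dudko, Y. Luo and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization. Variation II: $\psi^\bullet$-ql Siegel maps}, arXiv:2509.23031.

\bibitem[DLy22]{DLy22} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, preprint, 2022.

\bibitem[Eps99]{Eps99} A. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, Stony Brook IMS preprint, 1999.

\bibitem[FY23]{FY23} Y. Fu and F. Yang, \emph{Mating Siegel and parabolic quadratic polynomials}, arXiv:2305.15180.

\bibitem[FZ24]{FZ24} Y. Fu and Y. Zhang, \emph{Mating Siegel and Thurston quadratic polynomials}, arXiv:2402.17475.

\bibitem[HT04]{HT04} P. Ha\"issinsky and L. Tan, \emph{Convergence of pinching deformations and matings of geometrically finite polynomials}, Fund. Math. \textbf{181} (2004), 143--188.

\bibitem[Hub06]{Hub06} J. H. Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.

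\bibitem[Mak01]{Mak01} P. Makienko, \emph{Remarks on Ruelle operator and invariant line fields problem II}, arXiv:math/0110272.

\bibitem[McM98]{McM98} C. T. McMullen, \emph{Self-similarity of Siegel disks and Hausdorff dimension of Julia sets}, Acta Math. \textbf{180} (1998), 247--292.

\bibitem[Mil93]{Mil93} J. Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. \textbf{2} (1993), 37--83.

\bibitem[Mil04]{Mil04} J. Milnor, \emph{Pasting together Julia sets: a worked out example of mating}, Experiment. Math. \textbf{13} (2004), 55--92.

\bibitem[Mil06]{Mil06} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[PM12]{PM12} C. L. Petersen and D. Meyer, \emph{On the notions of mating}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{21} (2012), 839--876.

\bibitem[PZ04]{PZ04} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. (2) \textbf{159} (2004), 1--52.

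\bibitem[Ree92]{Ree92} M. Rees, \emph{A partial description of parameter space of rational maps of degree two: Part I}, Acta Math. \textbf{168} (1992), 11--87.

\bibitem[Shi00]{Shi00} M. Shishikura, \emph{On a theorem of M. Rees for matings of polynomials}, The Mandelbrot set, theme and variations, Cambridge University Press, 2000, 289--305.

\bibitem[Tan92]{Tan92} L. Tan, \emph{Matings of quadratic polynomials}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 589--620.

\bibitem[WYZZ]{WYZZ} S. Wang, F. Yang, G. Zhang and Y. Zhang, \emph{Local connectivity of Julia sets of some rational maps with Siegel disks}, arXiv:2106.07450.

\bibitem[YZ01]{YZ01} M. Yampolsky and S. Zakeri, \emph{Mating Siegel quadratic polynomials}, J. Amer. Math. Soc. \textbf{14} (2001), 25--78.

\bibitem[Yan15]{Yan15} J. Yang, \emph{Mating the Basilica with a Siegel disk}, Conform. Geom. Dyn. \textbf{19} (2015), 258--297.

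\bibitem[Yoc95]{Yoc95} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque \textbf{231} (1995), 3--88.

\end{thebibliography}

\end{document}
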